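\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\boldsymbol F}
\newcommand{\G}{\boldsymbol G}
\newcommand{\x}{\boldsymbol x}
\newcommand{\y}{\boldsymbol y}
\newcommand{\z}{\boldsymbol z}
\newcommand{\h}{\boldsymbol h}
\newcommand{\va}{\boldsymbol a}
\newcommand{\vb}{\boldsymbol b}
\newcommand{\vt}{\boldsymbol t}
\newcommand{\vu}{\boldsymbol u}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\be}{\boldsymbol\beta}
\newcommand{\ga}{\boldsymbol\gamma}
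\newcommand{\0}{\boldsymbol 0}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[A uniform version of Birch's theorem]{Birch's asymptotic formula with an error term independent of the coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a system of $R$ integral forms of degree $d\ge2$ in $n$ variables, and let $r$ be the least codimension of the singular locus of a form in its complex pencil. Let $N(\F;B)$ count the integer zeros of $\F$ in a box dilated by $B$. We prove that if $r>Rd2^d$, then
$$N(\F;B)=c(\F)B^{n-Rd}+O(B^{n-Rd-\delta})$$
for all $B\ge1$, where $c(\F)$ is the Hardy--Littlewood constant, and where $\delta>0$ and the implied constant depend only on $n$, $d$ and $R$. The coefficients may be arbitrarily large in comparison with $B$. Moreover, one can take $\delta=1-O_{d,R}(r^{-1/2})$, whereas no $\delta>1$ is admissible. In particular, the Manin--Peyre formula holds uniformly over all smooth hypersurfaces of degree $d$ in $\PP^{n-1}$ when $n>d2^d$.
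\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the number of integer zeros of a system of forms, and what can be said about it when nothing is known about the size of the coefficients. Consider first a non-singular form $F\in\Z[x_1,\dots,x_n]$ of degree $d\ge2$, with $n\ge5$. It has $O(B^{n-2+\epsilon})$ zeros with $|\x|\le B$, and Heath-Brown's uniform dimension growth conjecture \cite{HB02} asks for such bounds with a constant independent of $F$ (see Salberger \cite{Sa}). Stronger uniform bounds are known in higher degree. Building on \cite{HB94}, Marmon \cite[Theorem 1.2]{Ma} obtained $O_{n,d,\epsilon}(B^{n-3+\epsilon})$ for $d\ge4$ and $n\ge29$. Verzobio \cite{Ve} proved the same bound for $d\ge50$ and $n\ge5$, and conjectured it for all $d\ge3$ and $n\ge5$. These results give upper bounds only, and for $d\ge4$ they exceed the expected order $B^{n-d}$ by a power of $B$.

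The circle method gives an asymptotic formula, but its error term depends on the coefficients. To state it, let $\F=(F_1,\dots,F_R)$ be forms of degree $d\ge2$ in $\Z[x_1,\dots,x_n]$, let $\fB\subseteq[-1,1]^n$ be a box of positive volume, and put
$$N(\F;B)=\#\{\x\in B\fB\cap\Z^n:\ \F(\x)=\0\}.$$
Write
$$S_{q,\va}=q^{-n}\sum_{\x\bmod q}e(\va\cdot\F(\x)/q),\qquad I(\ga)=\int_{\fB}e(\ga\cdot\F(\vt))\,d\vt.$$
The Hardy--Littlewood constant is $c(\F)=\fS\fJ$, where
$$\fS=\sum_{q=1}^\infty\ \sum_{\substack{\va\bmod q\\(\va,q)=1}}S_{q,\va},\qquad \fJ=\int_{\R^R}I(\ga)\,d\ga.$$
For a field $k$, we define
$$r_k(\F)=\min_{\vb\in\overline k^R\setminus\{\0\}}\codim\{\x\in\overline k^n:\ \nabla(\vb\cdot\F)(\x)=\0\},$$
and we put $r(\F)=r_\Q(\F)$. Thus a single non-singular form has $r(F)=n$. Birch's theorem \cite{Bi}, in the form given by Dietmann \cite{Di} and Schindler \cite{Sc}, shows that if $r(\F)>R(R+1)(d-1)2^{d-1}$, then
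\begin{equation}\label{birch}
N(\F;B)=c(\F)B^{n-Rd}+O_{\F}(B^{n-Rd-\delta})
\end{equation}
for some $\delta>0$. For $R=1$ fewer variables suffice, by work of Browning and Prendiville \cite{BP} and of Diao and Wurzinger \cite{DW}. Rydin Myerson \cite{RM1,RM2,RM3} proved \eqref{birch} for smooth complete intersections with $n\ge Rd2^d+R$, assuming that $\F$ is generic when $d\ge4$.

It is natural to ask whether the dependence on $\F$ in \eqref{birch} can be removed altogether. Our first theorem says that it can.

\begin{te}\label{thm1}
Let $d\ge2$ and $R\ge1$. There are positive constants $C$ and $\delta$, depending only on $n$, $d$ and $R$, with the following property. If $r(\F)>Rd2^d$, then $\fS$ and $\fJ$ converge absolutely, and for all $B\ge1$ one has
\begin{equation}\label{main}
\bigl|N(\F;B)-c(\F)B^{n-Rd}\bigr|\le CB^{n-Rd-\delta}.
\end{equation}
\end{te}

\begin{rmk}
Taking $B=1$ gives $c(\F)\ll_{n,d,R}1$, and hence $N(\F;B)\ll_{n,d,R}B^{n-Rd}$.

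Suppose that $\F$ defines a smooth complete intersection in $\PP^{n-1}$. Then $r(\F)\ge n-R+1$. Indeed, a singular locus of $\vb\cdot\F$ of projective dimension at least $R-1$ would meet the zero locus of $R-1$ further members of the pencil, and this would produce a singular point. If $n\ge Rd2^d+R$, then M\"obius inversion in \eqref{main} with $\fB=[-1,1]^n$ shows that the number of rational points of naive height at most $B$ is
$$\frac{c(\F)}{2\zeta(n-Rd)}B^{n-Rd}+O_{n,d,R}(B^{n-Rd-\delta}).$$
This is the formula of Manin and Peyre, with an error term that does not depend on the variety.
\end{rmk}

The closest earlier result that we know is due to van Ittersum \cite{vI}, who made the error term in \eqref{birch} explicit. Let $H(\F)$ be the largest modulus of a coefficient of $\F$. For a non-singular form his error term is
$$O\bigl(H(F)^{1+n/((d-1)2^{d-1})}B^{n-d-\delta}\bigr),$$
with a certain $\delta<1$. This is $o(B^{n-d})$ only if $H(F)\le B^{O_d(1/n)}$, whereas Theorem \ref{thm1} places no restriction on $H(F)$. On the other hand, for $R=1$ we need $r(F)>d2^d$ in place of Birch's condition $r(F)>(d-1)2^d$. We do not know whether \eqref{main} holds in the remaining range.

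Our second theorem determines the best exponent in \eqref{main} in the limit as $r(\F)\to\infty$.

\begin{te}\label{thm2}
Let $d\ge2$ and $r\ge R\ge1$ be integers such that
$$\eta:=5R^3\Bigl(\frac{d^32^d}{r-R+1}\Bigr)^{1/2}<1.$$
Then \eqref{main} holds with $\delta=1-\eta$ for all $\F$ with $r(\F)\ge r$ and all $B\ge1$, where $C$ depends only on $n$, $d$ and $R$.
\end{te}

\begin{rmk}
No $\delta>1$ is admissible. If $\fB=[-1,1]^n$ and $c(\F)>0$, then $N(\F;B)$ is constant between consecutive integers, while the main term changes by $\gg_{\F}B^{n-Rd-1}$. There is also an obstruction that is unrelated to the boundary of the box. The forms
$$x_1^d+\dots+x_{n-2}^d-x_{n-1}^d+ax_n^d$$
have $\gg B^{n-d-1}$ zeros with $x_n=0$, uniformly in $a$. As $a\to\infty$ their singular series stay bounded, and their singular integrals tend to $0$.
\end{rmk}

When the coefficients are large, the usual approximation on the major arcs is not available. We therefore do not compare $N(\F;B)$ with $c(\F)$ directly. We compare $N(\F;B)$ with $N(\F;2B)$ and sum over dyadic scales. For this we count zeros modulo a large prime $Q$. We show that a single invertible matrix modulo $Q$ carries every frequency at which the exponential sum is large into a small set of major arcs. For most $Q$, this expresses both counts as weighted counts of the same lattice points, and the weighted count scales correctly by homogeneity. The use of the modulus $Q$ keeps the losses independent of $n$, as Theorem \ref{thm2} requires.

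\section*{Notation}

A \emph{system} is an $R$-tuple of forms of degree $d$ in $n$ variables, with integer coefficients unless a field is specified. A \emph{box} is a product of bounded intervals. We write $|\cdot|$ for the supremum norm, $\|\cdot\|$ for the distance in this norm to the nearest integer vector, $\T=\R/\Z$, and $e(z)=e^{2\pi iz}$. The number of distinct prime factors of $D$ is $\omega(D)$. We put
$$m=(d-1)n,\qquad C_0=d\binom{n+d-1}{d}+n+1,\qquad \Omega=\Z^n\cap[-2B,2B]^n.$$
Statements involving $\epsilon$ hold for every $\epsilon>0$. Implied constants, and the meaning of ``$B$ is large'', may depend on $n,d,R,\epsilon$ and on the parameters $A,\kappa,\tau,\ell$ introduced below. Except in Proposition \ref{fixed}, they do not depend on $\F$ or $\fB$.

\section{Preliminaries}

Throughout the rest of the paper, $r$ is an integer with $R\le r\le n$. We begin by reducing to systems whose coefficients are bounded by a power of $B$.

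\begin{lem}\label{open}
There is a finite set $\mathcal D$ of integer polynomials in the coefficients of a system, depending only on $n,d,R,r$, with the following property. A system $\F$ over a field $k$ has $r_k(\F)\ge r$ if and only if $\Theta(\F)\ne0$ for some $\Theta\in\mathcal D$.
\end{lem}

\begin{proof}
Let $\mathbb A$ be the affine space of systems over $\Z$. The equations $\nabla(\vb\cdot\F)(\x)=\0$ define a closed subscheme of $\mathbb A\times\PP^{R-1}\times\PP^{n-1}$, which is proper over $\mathbb A\times\PP^{R-1}$. By upper semicontinuity, the points of $\mathbb A\times\PP^{R-1}$ whose fibre has dimension at least $n-r$ form a closed set. Its image in $\mathbb A$ is closed, and it is the locus where $r_k(\F)<r$. Take $\mathcal D$ to be a set of equations for this image.
\end{proof}

The next lemma refines an argument of Heath-Brown \cite[Theorem 4]{HB02}.

\begin{lem}\label{height}
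Let $B$ be large and let $r(\F)\ge r$. Then there is a system $\F'$ with $r(\F')\ge r$ and $H(\F')\le B^{C_0}$ which has the same zeros in $\Omega$ as $\F$.
\end{lem}

\begin{proof}
Let $Z$ be the set of zeros of $\F$ in $\Omega$, and let $\mathcal V$ be the space of rational forms of degree $d$ that vanish on $Z$. It is defined by linear equations with integer coefficients of size $O(B^d)$. By Cramer's rule it has a basis of integral forms with coefficients $O(B^{C_0-n-1})$. We use this basis to put coordinates on $\mathcal V^R$.

Choose $\Theta\in\mathcal D$ with $\Theta(\F)\ne0$, and for each $\x\in\Omega\setminus Z$ choose $i(\x)$ with $F_{i(\x)}(\x)\ne0$. The polynomial
$$\F'\longmapsto\Theta(\F')\prod_{\x\in\Omega\setminus Z}F'_{i(\x)}(\x)$$
on $\mathcal V^R$ has degree $O(B^n)$ and does not vanish at $\F$. Hence it is non-zero at some $\F'$ with integer coordinates of size $O(B^n)$. This $\F'$ has the required properties.
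\end{proof}

In view of Lemma \ref{height}, we shall mostly work under the hypothesis
\begin{equation}\label{hyp}
B\text{ is large},\qquad r(\F)\ge r,\qquad H(\F)\le B^{C_0}.
\end{equation}
Call a prime $p$ \emph{good} if $p>d$ and $r_{\FF_p}(\F)\ge r$. For $\h=(\h_1,\dots,\h_{d-1})\in\Z^m$, let $M(\h)$ be the $n\times R$ integer matrix with $(j,i)$ entry
$$(\h_1\cdot\nabla)\cdots(\h_{d-1}\cdot\nabla)\frac{\partial F_i}{\partial x_j}.$$
It is linear in each of $\h_1,\dots,\h_{d-1}$.

\begin{lem}\label{good}
Assume \eqref{hyp}. Then all but $O(1)$ primes $p\ge B/4$ are good. If $p$ is good, $1\le L\le4p$, and $\vb\in\Z^R$ is non-zero modulo $p$, then
\begin{align}
\#\{\h\in\Z^m:\ |\h|\le L,\ M(\h)\vb\equiv\0\ (\mathrm{mod}\ p)\}&\ll L^{m-r},\label{g1}\\
\#\{\h\in\Z^m:\ |\h|\le L,\ \rank_{\FF_p}M(\h)<R\}&\ll L^{m-(r-R+1)},\label{g2}\\
\#\{\x\in\Z^n:\ |\x|\le L,\ \vb\cdot\F(\x)\equiv0\ (\mathrm{mod}\ p)\}&\ll L^{n-1}.\label{g3}
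\end{align}
\end{lem}

\begin{proof}
By Lemma \ref{open}, every prime $p>d$ that is not good divides a non-zero integer $\Theta(\F)$ of size $B^{O(1)}$. This proves the first assertion.

Let $p$ be good. For non-zero $\vb\in\overline\FF_p^R$, the equations $M(\h)\vb=\0$ define a cone $Z_{\vb}$ in affine $m$-space. We use Birch's diagonal argument \cite{Bi}. On the diagonal $\h=(\x,\dots,\x)$ one has $M(\h)\vb=(d-1)!\,\nabla(\vb\cdot\F)(\x)$. The diagonal has codimension $m-n$ and meets every component of $Z_{\vb}$, so that
$$\dim Z_{\vb}\le(n-r)+(m-n)=m-r.$$
The locus where $M(\h)$ has rank less than $R$ is the union of the $Z_{\vb}$ over $\vb\in\PP^{R-1}$, so its dimension is at most $m-r+R-1$. Also $\vb\cdot\F$ is a non-zero polynomial modulo $p$, since $r\ge1$.

The three bounds now follow from a standard estimate (see \cite[Lemma 2.5]{BP}). If a subvariety of affine $s$-space over $\FF_p$ has dimension at most $v$ and is defined by $O(1)$ equations of degree $O(1)$, then $O_s(L^v+L^sp^{v-s})$ integer points of $[-L,L]^s$ reduce to it.
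\end{proof}

We turn to exponential sums. For $\al\in\T^R$, put
$$S(\al;X)=\sum_{\x\in X\fB\cap\Z^n}e(\al\cdot\F(\x))$$
and
$$\mathcal Z(\al;L,\zeta)=\{\h\in\Z^m:\ |\h|\le L,\ \|M(\h)\al\|\le\zeta\}.$$

\begin{lem}\label{weyl}
Let $B\ge2$ and $1\le L\le B$. Let $\mathcal X\subseteq[-2B,2B]^n$ be a box, and let $g$ be a real polynomial of degree less than $d$. Then
$$\Bigl|B^{-n}\sum_{\x\in\mathcal X\cap\Z^n}e(\al\cdot\F(\x)+g(\x))\Bigr|^{2^{d-1}}\ll(\log B)^nL^{-m}\,\#\mathcal Z(\al;L,L^{d-1}B^{-d}).$$
The implied constant depends only on $n$ and $d$.
\end{lem}

This is the inequality of Weyl, Davenport and Birch \cite[Lemmas 2.1--2.4]{Bi}, which we quote. It is obtained by differencing $d-1$ times, which removes $g$, and then applying Davenport's shrinking lemma to each of $\h_1,\dots,\h_{d-1}$. Neither step involves the size of the coefficients. See \cite[Section 3]{RM1} and \cite[Section 2.1]{vI} for versions with lower order terms in which this uniformity is recorded.

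The sets $\mathcal Z$ for different $\al$ have large intersections. The next lemma is an approximate version of Lovett's positive correlation inequality for multilinear forms over finite fields \cite{Lo}.

\begin{lem}\label{corr}
Let $L\ge1$, and suppose that $\#\mathcal Z(\al_i;L,\zeta)\ge\sigma L^m$ for $1\le i\le k$. Then there are at least $5^{-mk}\sigma^kL^m$ vectors $\h\in\Z^m$ with $|\h|\le2L$ and $\|M(\h)\al_i\|\le2^{d-1}\zeta$ for all $i$.
\end{lem}

\begin{proof}
There are at least $L^m(\sigma L^m)^k$ integer tuples $(\h,\vu_1,\dots,\vu_k)$ with $|\h|\le L$ and $\h+\vu_i\in\mathcal Z(\al_i;L,\zeta)$ for all $i$. They satisfy $|\vu_i|\le2L$. Hence we can fix $\vu_1,\dots,\vu_k$ so that the map
$$\Lambda(\h)=\bigl(M(\h+\vu_i)\al_i\bigr)_{1\le i\le k}$$
satisfies $\|\Lambda(\h)\|\le\zeta$ for at least $5^{-mk}\sigma^kL^m$ vectors with $|\h|\le L$.

The map $\Lambda$ is affine in each block $\h_j$. For fixed $\h_2,\dots,\h_{d-1}$, subtract one solution $\h_1$, if there is one, from all the solutions. This gives at least as many solutions of
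$$\|\Lambda(\h)-\Lambda(\0,\h_2,\dots,\h_{d-1})\|\le2\zeta$$
with $|\h_1|\le2L$ and $|\h_j|\le L$ for $j\ge2$. The new map is obtained from $\Lambda$ by replacing the first block of every $\vu_i$ by $\0$. Repeating the step for the other blocks proves the lemma.
\end{proof}

We next bound the contribution of the small values of $S(\al;X)$. The proof uses the idea that large values of an exponential sum repel one another, due to Bentkus and G\"otze \cite{BG} and M\"uller \cite{Mu}, together with the differencing argument of Rydin Myerson \cite{RM1}. We use repulsion by fractions with a good prime denominator. According to \cite{Ye}, Rydin Myerson has also used a $p$-adic form of repulsion to study systems of differing degrees.

\begin{lem}\label{small}
Assume \eqref{hyp} with $r>Rd2^d$. For $\kappa>0$ and $B\le X\le2B$ one has
$$\int_{\T^R}\min\{|S(\al;X)|,B^{n-\kappa}\}\,d\al\ll B^{n-Rd+\epsilon}\bigl(B^{-1/2^d}+B^{-\kappa/d}\bigr).$$
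\end{lem}

\begin{proof}
For $1\le L\le B$, let $\mathfrak E(L)$ be the set of $\al$ with $|S(\al;X)|\ge B^{n+\epsilon}L^{-r/2^d}$. We claim that
\begin{equation}\label{level}
\operatorname{meas}\mathfrak E(L)\ll(L^{d-1}B^{-d})^R.
\end{equation}
By Lemma \ref{good} there is a good prime $p$ with $\frac14B^dL^{1-d}\le p\le\frac12B^dL^{1-d}$. Note that $L\le B\le4p$. Suppose that $\al$ and $\al+\vb/p$ both lie in $\mathfrak E(L)$, where $\vb\not\equiv\0\pmod p$. We have
$$S(\al+\vb/p;X)\overline{S(\al;X)}=\sum_{\z}\sum_{\x}e\bigl(\vb\cdot\F(\x)/p+\al\cdot(\F(\x)-\F(\x+\z))\bigr),$$
where $|\z|\le4B$ and $\x$ runs over the box $X\fB\cap(X\fB-\z)$. Some inner sum therefore has modulus $\gg B^{n+2\epsilon}L^{-r/2^{d-1}}$. Since $\F(\x)-\F(\x+\z)$ has degree less than $d$ in $\x$, Lemma \ref{weyl} gives
$$\#\mathcal Z(\vb/p;L,L^{d-1}B^{-d})\gg B^\epsilon L^{m-r}.$$
As $L^{d-1}B^{-d}<1/p$, every $\h$ counted here satisfies $M(\h)\vb\equiv\0\pmod p$. This contradicts \eqref{g1} for large $B$. Hence the $p^R$ translates $\mathfrak E(L)+\vb/p$ are disjoint, and \eqref{level} follows.

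Put $t_0=B^{n+\epsilon-r/2^d}$. Since $R(d-1)2^d/r\le1-1/d$, it follows from \eqref{level} that for $t_0\le t\le B^n$ the set where $|S(\al;X)|\ge t$ has measure $O(B^{-Rd}(B^{n+\epsilon}/t)^{1-1/d})$. The integral in the lemma is therefore
$$\ll t_0+B^{-Rd}\int_0^{B^{n-\kappa}}(B^{n+\epsilon}/t)^{1-1/d}\,dt\ll t_0+B^{n-Rd-\kappa/d+\epsilon}.$$
This suffices, because $r\ge Rd2^d+1$.
\end{proof}

We also need to count solutions of polynomial congruences whose modulus may be much larger than the box. The description of the solutions in one variable that we use is classical (compare Stewart \cite{St}), and we include its proof.

\begin{lem}\label{lattice}
Let $W$ be a Borel function supported in $[-1,1]^n$, with total variation $O(1)$ on every line parallel to a coordinate axis. Let $g_1,\dots,g_R\in\Z[x_1,\dots,x_n]$ have degree at most $d$, and let $D$ be a positive integer. Let $\varrho$ be the proportion of $\x\in(\Z/D\Z)^n$ at which all the $g_i$ vanish. Then for $X\ge1$ one has
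$$\sum_{\substack{\x\in\Z^n\\ D\mid g_1(\x),\dots,g_R(\x)}}W(\x/X)=\varrho X^n\int_{\R^n}W(\vt)\,d\vt+O(d^{R\omega(D)}X^{n-1}).$$
\end{lem}

\begin{proof}
We first show that if $g\in\Z[t]$ has degree at most $d$, then the solutions of $g(t)\equiv0\pmod{p^k}$ form a union of at most $d$ residue classes with moduli dividing $p^k$. We may assume that $g$ is not constant. For a solution $t$, let $\theta\in\overline\Q_p$ be a root of $g$ nearest to $t$, and let
$$\mathcal U(t)=\{t'\in\Z:\ |t'-\theta|_p\le\max(|t-\theta|_p,p^{-k})\}.$$
This is the residue class of $t$ to a modulus dividing $p^k$. Let $t'\in\mathcal U(t)$. Then either $t'\equiv t\pmod{p^k}$, or $|t'-t|_p\le|t-\theta|_p$. In the second case $|t'-\theta'|_p\le|t-\theta'|_p$ for every root $\theta'$, so that $|g(t')|_p\le|g(t)|_p$. Thus $\mathcal U(t)$ consists of solutions. The classes attached to one root $\theta$ are nested, which proves our assertion.

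Two residue classes to moduli that are powers of $p$ are nested or disjoint. By the Chinese remainder theorem, the common solutions modulo $D$ of $R$ such congruences therefore form a disjoint union of at most $d^{R\omega(D)}$ residue classes with moduli dividing $D$.

Now define two measures on $[-X,X]\times\Z/D\Z$. Let $\mu_0$ give mass $1$ to each point $(x,x\bmod D)$ with $x\in\Z$. Let $\mu_1$ be the product of Lebesgue measure and the uniform probability measure. Both have total mass $O(X)$. The sum and the main term in the lemma are the integrals of
$$\Psi(\vt,\vu)=W(\vt/X)\,\mathbf 1_{g_1(\vu)=\dots=g_R(\vu)=0}$$
against $\mu_0^n$ and $\mu_1^n$, respectively. We replace $\mu_0$ by $\mu_1$ one coordinate at a time. It then suffices to show that $\int\Psi\,d(\mu_0-\mu_1)\ll d^{R\omega(D)}$ when the other coordinates are fixed. By the previous paragraph, this integral is a sum of at most $d^{R\omega(D)}$ terms of the shape
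$$\sum_{x\equiv a\ (\mathrm{mod}\ D')}w(x)-\frac1{D'}\int_\R w(t)\,dt,$$
where $w$ has total variation $O(1)$. Each such term is $O(1)$.
\end{proof}

Finally, we identify the limit of $N(\F;B)/B^{n-Rd}$ for a fixed system. For $R=1$ this is contained in Birch's theorem. In general it follows from Lemma \ref{small} by standard arguments, as in \cite{RM1}.

\begin{prop}\label{fixed}
If $r(\F)>Rd2^d$, then $\fS$ and $\fJ$ converge absolutely, and $N(\F;B)/B^{n-Rd}\to c(\F)$ as $B\to\infty$.
\end{prop}

\begin{proof}
In this proof constants may depend on $\F$ and $\fB$, so we may assume \eqref{hyp} with $r=r(\F)$. Put $P=B^{1/(2R+4)}$. For $U\le2P$, let $\fM(U)\subseteq\T^R$ be the set of points $\va/q+B^{-d}\ga$ with $q\le U$, $(\va,q)=1$ and $|\ga|\le U$. The arcs that make up $\fM(U)$ are disjoint.

Define $L$ and $\kappa$ by $L^{R(d-1)}=P^{1/2}$ and $B^{2^d\kappa}=L$. Suppose that $|S(\al;B)|\ge B^{n-\kappa}$. Lemma \ref{weyl} gives $\#\mathcal Z(\al;L,L^{d-1}B^{-d})\gg L^{m-1/2}(\log B)^{-n}$. By \eqref{g2}, applied with any good prime $p\ge L$, some $\h$ in this set has $\rank M(\h)=R$. Hence there is a non-singular $R\times R$ integer matrix $V$, with entries $O(L^{d-1})$, such that $\|V\al\|\le L^{d-1}B^{-d}$. By Cramer's rule, $\al$ lies within $O(P^{1/2}B^{-d})$ of a point with denominator $|\det V|\ll P^{1/2}$. Thus $\al\in\fM(P)$. It now follows from Lemma \ref{small} that, for some $0<\delta_1\le1$,
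\begin{equation}\label{minor}
\int_{\T^R\setminus\fM(P)}|S(\al;B)|\,d\al\ll B^{n-Rd}P^{-\delta_1}.
\end{equation}

On $\fM(2P)$ we split the sum into residue classes modulo $q$ and compare with an integral, as in \cite[Lemma 5.1]{Bi}. This gives
\begin{equation}\label{major}
S(\va/q+B^{-d}\ga;B)=B^nS_{q,\va}I(\ga)+O(B^{n-1}P^2).
\end{equation}
The measure of $\fM(2P)$ is $O(P^{2R+1}B^{-Rd})$, so the error term integrates to $O(B^{n-Rd}P^{-1})$. Put
$$\fS^*(U)=\sum_{q\le U}\ \sum_{\substack{\va\bmod q\\(\va,q)=1}}|S_{q,\va}|,\qquad \fJ^*(U)=\int_{|\ga|\le U}|I(\ga)|\,d\ga.$$
Integrating $|S(\al;B)|$ over $\fM(2P)\setminus\fM(P)$, we find from \eqref{minor} and \eqref{major} that
$$\fS^*(2P)\fJ^*(2P)-\fS^*(P)\fJ^*(P)\ll P^{-\delta_1}$$
for all large $P$. Hence $\fS^*(P)\fJ^*(P)$ is bounded. Both factors are positive and non-decreasing, so both are bounded, which proves absolute convergence. Since $N(\F;B)=\int_{\T^R}S(\al;B)\,d\al$, the limit now follows from \eqref{minor} and \eqref{major}.
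\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

Both theorems rest on the following proposition, which says that $N(\F;X)$ is nearly proportional to $X^{n-Rd}$ on a dyadic interval. Put
$$A_0=dR(R+1)+R+2,$$
and let $A,\kappa,\tau,\ell$ be positive numbers such that
\begin{equation}\label{param}
\begin{gathered}
A\ge A_0,\qquad \tau\ell(r-R+1)>2^{d-1}\kappa RA,\\
\xi:=(2R+1)\tau+R(d-1)\ell<1.
\end{gathered}
\end{equation}

\begin{prop}\label{scale}
Assume \eqref{hyp} and \eqref{param}. Then there are a prime $Q\in[B^A/2,B^A]$ and a real number $c$ such that, for all $X\in[B,2B]$,
$$N(\F;X)=cX^{n-Rd}+O\bigl(B^{n-Rd-1+\xi+\epsilon}+E(X)\bigr),$$
where
$$E(X)=Q^{-R}\sum_{\va\bmod Q}\min\{|S(\va/Q;X)|,B^{n-\kappa}\}.$$
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $Q$.} Call a tuple $(\x_0,\dots,\x_R)\in\Omega^{R+1}$ \emph{exceptional} for $Q$ if there are integers $\lambda_0,\dots,\lambda_R$, with $|\lambda_i|\le R!B^{Rd}$, such that the vector $\sum_i\lambda_i\F(\x_i)$ is non-zero but divisible by $Q$. There are $O(B^{dR(R+1)})$ choices for the $\lambda_i$.

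The interval $[B^A/2,B^A]$ contains $\gg B^A/\log B$ good primes, and only $O(1)$ of them divide a given non-zero integer of size $B^{O(1)}$. Averaging over these primes, we find a good prime $Q$ for which both
\begin{equation}\label{Q1}
\#\{\x\in\Omega:\ \F(\x)\ne\0,\ Q\mid\F(\x)\}\ll B^{n-A}\log B\ll B^{n-Rd-1}
\end{equation}
and
\begin{equation}\label{Q2}
\#\{\text{exceptional tuples}\}\ll B^{(n+dR)(R+1)-A}\log B\ll B^{(n-1)(R+1)}.
\end{equation}
Let $\mathcal G=(Q^{-1}\Z/\Z)^R$. By orthogonality and \eqref{Q1},
\begin{equation}\label{orth}
N(\F;X)=Q^{-R}\sum_{\al\in\mathcal G}S(\al;X)+O(B^{n-Rd-1}).
\end{equation}

\emph{Step 2: the large values of $S$.} Put $T=\lceil B^\tau\rceil$ and $L=B^\ell$, so that $L\le B$. Let $\mathcal E$ be the set of $\al\in\mathcal G$ such that $|S(\al;X)|\ge B^{n-\kappa}$ for some $X\in[B,2B]$. We use a maximal dissociated set, as in Chang's work on Freiman's theorem \cite{Ch}. Choose $\al_1,\dots,\al_k\in\mathcal E$, with $k\ge0$ maximal, so that the $T^k$ sums
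$$t_1\al_1+\dots+t_k\al_k\qquad(t_i\in\Z,\ 0\le t_i<T)$$
are distinct. Then $T^k\le Q^R$, and hence $k\le RA/\tau$. By maximality, every $\al\in\mathcal E$ satisfies a relation with integer coefficients
\begin{equation}\label{span}
q\al=t_1\al_1+\dots+t_k\al_k,\qquad 1\le q<T,\quad |t_i|<T.
\end{equation}

By Lemmas \ref{weyl} and \ref{corr}, the number of $\h\in\Z^m$ with $|\h|\le2L$ and
$$\|M(\h)\al_i\|\le2^{d-1}L^{d-1}B^{-d}\qquad(1\le i\le k)$$
is $\gg L^mB^{-2^{d-1}\kappa RA/\tau}(\log B)^{-O(1)}$. By \eqref{param} and \eqref{g2}, this exceeds the number of $\h$ with $|\h|\le2L$ for which $M(\h)$ has rank less than $R$ modulo $Q$. We may therefore select $R$ rows of a suitable $M(\h)$ to obtain an $R\times R$ integer matrix $V$ with
$$Q\nmid\det V,\qquad \|V\al_i\|\le2^{d-1}L^{d-1}B^{-d}\quad(1\le i\le k).$$
Put $K=4^d(RA/\tau)TL^{d-1}$. It follows from \eqref{span} that for every $\al\in\mathcal E$ there is a positive integer $q\le T$ with
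\begin{equation}\label{cover}
\|qV\al\|\le K(2B)^{-d}.
\end{equation}
Note that $V$, $T$ and $K$ do not depend on $X$.

\emph{Step 3: a smooth cut-off.} Fix an even smooth function $\psi_0:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\phi_0$ be its Fourier transform. For $\z\in\R^R$ put $\psi(\z)=\prod_i\psi_0(z_i)$ and $\phi(\z)=\prod_i\phi_0(z_i)$. With $\rho=KX^{-d}$, define a function on $\T^R$ by
$$\chi_X(\be)=\sum_{q\le T}\ \sum_{\substack{\va\in\Z^R\\(\va,q)=1}}\psi\Bigl(\frac{\be-\va/q}{\rho}\Bigr).$$
Since $\rho T^2\ll B^{\xi-d}$, the summands have disjoint supports, and so $0\le\chi_X\le1$. By \eqref{cover} we have $\chi_X(V\al)=1$ for $\al\in\mathcal E$. Hence inserting the factor $\chi_X(V\al)$ in the sum in \eqref{orth} changes the right-hand side by at most $E(X)$.

We have $\chi_X(\be)=\sum_{\y\in\Z^R}\nu_X(\y)e(-\be\cdot\y)$, where
\begin{equation}\label{nu}
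\nu_X(\y)=\rho^R\phi(\rho\y)\sum_{q\le T}\ \sum_{\substack{\va\bmod q\\(\va,q)=1}}e(\va\cdot\y/q).
\end{equation}
Now $\rho^RT^{R+1}\ll B^{\xi-Rd}$ and $\rho\gg B^{\tau-d}$, and $\phi$ decays faster than any power. Therefore
\begin{equation}\label{nubound}
\nu_X(\y)\ll B^{\xi-Rd},\qquad \sum_{|\y|>B^d}|\nu_X(\y)|\ll B^{\xi-Rd-1}.
\end{equation}
By orthogonality,
$$Q^{-R}\sum_{\al\in\mathcal G}\chi_X(V\al)S(\al;X)=\sum_{\x\in X\fB\cap\Z^n}\ \sum_{\substack{\y\in\Z^R\\V^{\mathsf T}\y\equiv\F(\x)\ (\mathrm{mod}\ Q)}}\nu_X(\y).$$
Let $\Omega_1$ be the set of $\x\in\Omega$ for which the congruence has a solution with $|\y|\le B^d$. Since $Q\nmid\det V$ and $Q>2B^d$, this solution is unique, and we denote it by $\y(\x)$. Using \eqref{nubound}, we arrive at
\begin{equation}\label{step3}
N(\F;X)=\sum_{\x\in\Omega_1\cap X\fB}\nu_X(\y(\x))+O\bigl(B^{n-Rd-1+\xi}+E(X)\bigr).
\end{equation}

\emph{Step 4: from congruences to equations.} By \eqref{g3}, there is a constant $C_1=C_1(n,d,R)\ge1$ such that at most $C_1B^{n-1}$ points $\x\in\Omega$ have $\F(\x)\bmod Q$ in any given proper subspace of $\FF_Q^R$. If $\#\Omega_1\le2C_1B^{n-1}$, then \eqref{nubound} and \eqref{step3} prove the proposition with $c=0$. We assume from now on that $\#\Omega_1>2C_1B^{n-1}$.

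Choosing one point at a time, we obtain at least $B^{(n-1)R}$ tuples $(\x_1,\dots,\x_R)\in\Omega_1^R$ for which $\F(\x_1),\dots,\F(\x_R)$ are linearly independent modulo $Q$. By \eqref{Q2}, we can fix one of them so that $(\x,\x_1,\dots,\x_R)$ is exceptional for only $O(B^{n-1})$ points $\x\in\Omega$. Let $\Phi$ and $Y$ be the matrices with columns $\F(\x_i)$ and $\y(\x_i)$, respectively. Then $\Phi\equiv V^{\mathsf T}Y\pmod Q$, and both $\Phi$ and $Y$ are invertible modulo $Q$. Define forms of degree $d$ with rational coefficients by
$$\G=Y\Phi^{-1}\F.$$
Their denominators divide $\Delta=|\det\Phi|$, which is prime to $Q$ and of size $B^{O(1)}$. Moreover $V^{\mathsf T}\G\equiv\F\pmod Q$. Thus the set
$$\Omega_2=\{\x\in\Omega:\ \G(\x)\in\Z^R,\ |\G(\x)|\le B^d\}$$
is contained in $\Omega_1$, and $\y(\x)=\G(\x)$ for $\x\in\Omega_2$.

Conversely, let $\x\in\Omega_1$, and suppose that $(\x,\x_1,\dots,\x_R)$ is not exceptional. By Cramer's rule,
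$$(\det Y)\y(\x)=\lambda_1\y(\x_1)+\dots+\lambda_R\y(\x_R),$$
where $\det Y$ and the $\lambda_i$ are integers of modulus at most $R!B^{Rd}$. Applying $V^{\mathsf T}$ gives
$$(\det Y)\F(\x)\equiv\lambda_1\F(\x_1)+\dots+\lambda_R\F(\x_R)\pmod Q.$$
As the tuple is not exceptional, this congruence is an equality. Hence $\F(\x)=\Phi Y^{-1}\y(\x)$, so that $\G(\x)=\y(\x)$ and $\x\in\Omega_2$. We conclude that $\#(\Omega_1\setminus\Omega_2)\ll B^{n-1}$. By \eqref{step3} and both bounds in \eqref{nubound},
\begin{equation}\label{step4}
N(\F;X)=\sum_{\substack{\x\in X\fB\cap\Z^n\\\G(\x)\in\Z^R}}\nu_X(\G(\x))+O\bigl(B^{n-Rd-1+\xi}+E(X)\bigr).
\end{equation}

\emph{Step 5: homogeneity.} By M\"obius inversion, the double sum in \eqref{nu} equals
$$\sum_{\substack{s\le T\\ \y\in s\Z^R}}w_s,\qquad\text{where}\qquad w_s=s^R\sum_{t\le T/s}\mu(t).$$
Here $\sum_{s\le T}|w_s|\le T^{R+1}$. Since $\G$ is homogeneous of degree $d$, we have $\rho\G(\x)=K\G(\x/X)$. Put
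$$W(\vt)=\mathbf 1_{\fB}(\vt)\,\phi(K\G(\vt)),$$
which does not depend on $X$. The sum in \eqref{step4} is then
\begin{equation}\label{step5}
K^RX^{-Rd}\sum_{s\le T}w_s\sum_{\substack{\x\in\Z^n\\ \Delta\G(\x)\equiv\0\ (\mathrm{mod}\ s\Delta)}}W(\x/X).
\end{equation}
A line can be cut into at most $d$ intervals on which $KG_i$ is monotone. Hence $\phi_0(KG_i(\vt))$ has variation at most $d\int|\phi_0'|$ on any line, whatever the size of the coefficients of $KG_i$. So $W$ satisfies the hypothesis of Lemma \ref{lattice}.

We apply that lemma to the integral forms $\Delta\G$ with modulus $s\Delta$, and write $\varrho_s$ for the corresponding density. Since $s\Delta\le B^{O(1)}$, we have $d^{R\omega(s\Delta)}\ll B^\epsilon$. Thus \eqref{step5} equals
$$cX^{n-Rd}+O(B^{n-Rd-1+\xi+\epsilon}),\qquad c=K^R\sum_{s\le T}w_s\varrho_s\int_{\R^n}W(\vt)\,d\vt.$$
As $c$ does not depend on $X$, the proposition follows from \eqref{step4}.
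\end{proof}

The number $c$ in Proposition \ref{scale} depends on $B$ and on the choices made in the proof. The next lemma removes the need to evaluate it.

\begin{lem}\label{tele}
Let $r>Rd2^d$ and $\delta>0$. Suppose that whenever \eqref{hyp} holds, one has
\begin{equation}\label{double}
\frac{N(\F;2B)}{(2B)^{n-Rd}}-\frac{N(\F;B)}{B^{n-Rd}}\ll B^{-\delta}.
\end{equation}
Then $N(\F;B)=c(\F)B^{n-Rd}+O_\delta(B^{n-Rd-\delta})$ for all $\F$ with $r(\F)\ge r$ and all $B\ge1$.
\end{lem}

\begin{proof}
The left-hand side of \eqref{double} depends on $\F$ only through its zeros in $\Omega$. By Lemma \ref{height}, the bound therefore holds for large $B$ with no restriction on $H(\F)$. For bounded $B$ it is trivial. We sum \eqref{double} with $B,2B,4B,\dots$ in place of $B$, and identify the limit by Proposition \ref{fixed}. This gives
$$c(\F)-\frac{N(\F;B)}{B^{n-Rd}}\ll\sum_{j\ge0}(2^jB)^{-\delta}\ll_\delta B^{-\delta}.$$
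Only the value of the limit is taken from Proposition \ref{fixed}, so the implied constant is independent of $\F$ and $\fB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Absolute convergence was shown in Proposition \ref{fixed}. Take $r=Rd2^d+1$ and
$$A=A_0+C_0+d,\qquad \tau=\frac1{4(2R+1)},\qquad \ell=\frac1{4R(d-1)},\qquad \kappa=\frac{\tau\ell}{2^dRA}.$$
Then \eqref{param} holds with $\xi=1/2$.

Assume \eqref{hyp}. The partial derivatives of $S(\al;X)$ with respect to $\al$ are $O(B^{n+d+C_0})$. Hence $E(X)$ differs from the integral in Lemma \ref{small} by
$$O(B^{n+d+C_0}Q^{-1})=O(B^{n-A_0})=O(B^{n-Rd-1}).$$
Since $\kappa/d<2^{-d}$, that lemma gives $E(X)\ll B^{n-Rd-\kappa/d+\epsilon}$. We apply Proposition \ref{scale} with $X=B$ and $X=2B$, and eliminate $c$. This proves \eqref{double} with $\delta=\kappa/(2d)$, and the theorem follows from Lemma \ref{tele}.
\end{proof}

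For Theorem \ref{thm2} we choose $A$ independently of $n$, and we choose $\kappa$ so large that $E(X)$ can be estimated trivially.

\begin{proof}[Proof of Theorem \ref{thm2}]
The hypothesis $\eta<1$ implies that $r>Rd2^d$. Put $\eta_1=0.99\,\eta$ and
$$A=A_0,\qquad \kappa=Rd+1,\qquad \tau=\frac{\eta_1}{2(2R+1)},\qquad \ell=\frac{\eta_1}{2R(d-1)}.$$
Then $\xi=\eta_1<1$, and the second condition in \eqref{param} becomes
$$\eta_1^2(r-R+1)>2^{d+1}R^2(2R+1)(d-1)(Rd+1)A_0.$$
We have $2R+1\le3R$, $(d-1)(Rd+1)\le Rd^2$ and $A_0\le4dR^2$. So the right-hand side is at most $24R^6d^32^d$. The left-hand side equals $25(0.99)^2R^6d^32^d$, which is larger. Thus \eqref{param} holds.

By definition, $E(X)\le B^{n-Rd-1}$. We apply Proposition \ref{scale} with $\epsilon=\eta-\eta_1$, at $X=B$ and $X=2B$. This proves \eqref{double} with $\delta=1-\eta$. Since $r\le n$, all the implied constants can be bounded in terms of $n$, $d$ and $R$, and Lemma \ref{tele} completes the proof.
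\end{proof}

\end{document}
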